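\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathrm d}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Tc}{\mathcal T}
\newcommand{\bU}{\mathbf U}
\newcommand{\be}{\mathbf e_1}
\newcommand{\bk}{\boldsymbol k}
\newcommand{\me}{\mathfrak e}
\newcommand{\ms}{\mathfrak s}
\newcommand{\mt}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\trip}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Noise-induced blowup for the primitive equations]{Noise-induced blowup for the stochastic primitive equations without horizontal viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

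\begin{abstract}
We consider the primitive equations without horizontal viscosity, with or without vertical viscosity and rotation, for flows that depend on one horizontal variable. We prove that additive white noise on ten Fourier modes makes the solution from \emph{every} analytic initial datum blow up in arbitrarily short time with positive probability. In particular, there is no invariant measure on analytic functions. At the singularity the horizontal velocity stays bounded in $C^{1/2}$, while its gradient and the vertical velocity grow like $(T^*-t)^{-1/2}$. The singularity is a square-root branch point, which a complex characteristic of an unstable shear flow carries to the real domain. We show that this mechanism needs no horizontal symmetry and is stable under perturbation of the data, vertical viscosity, rotation and white noise. Without noise, it gives an open set of analytic data that blow up for the hydrostatic Navier--Stokes equations.
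\end{abstract}

\maketitle

MSC Subject Classifications: 35Q86, 60H15, 35B44, 35A20, 76M35

Keywords: stochastic primitive equations; blowup; hydrostatic Euler equations; hydrostatic Navier--Stokes equations; complex characteristics

\section{Introduction}

We study the stochastic primitive equations (PEs) without horizontal viscosity, for flows that are independent of the second horizontal coordinate:
\begin{subequations}\label{PE}
\begin{align}
&\dd V+(u\partial_xV+w\partial_zV-\nu\partial_{zz}V+f_0V^\perp+\partial_xp\,\be)\,\dd t=\dd W,\\
&\partial_zp=0,\\
&\partial_xu+\partial_zw=0.
\end{align}
\end{subequations}
Here $V=(u,v)$ is the horizontal velocity, $V^\perp=(-v,u)$, $\be=(1,0)$, $w$ is the vertical velocity and $p$ is the pressure. The vertical viscosity $\nu\ge0$ and the Coriolis parameter $f_0\in\mathbb R$ are arbitrary, and $W$ is a Wiener process with values in analytic functions. All fields are $2\pi$-periodic in $x$ and $z$, with $V$ even and $w$ odd in $z$. For $\nu=0$ these are the hydrostatic Euler equations, and for $\nu>0$ the hydrostatic Navier--Stokes equations.

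In both cases Hu and Lin \cite{HL} constructed local solutions of the three-dimensional stochastic PEs in analytic classes. They left global existence unresolved, and noted that for $\nu>0$ it was open even without noise. Hu, Lin and Liu \cite{HLL} later found multiplicative noises that give global solutions with high probability. We show that additive noise has the opposite effect. There are four difficulties.

\begin{enumerate}
\item The blowup proofs in \cite{CINT,Wo,CIL} restrict the equation to a symmetry axis. Noise destroys the symmetry. Moreover, for $\nu>0$ and $f_0=0$ the restricted equation has global solutions \cite{CO}. A different mechanism is needed.

\item The equations are ill-posed in Sobolev spaces \cite{Re,HN}, and Cauchy--Kovalevskaya estimates give control only for a fraction of the lifespan. They can show that a norm becomes large, but not that it becomes infinite. We must follow the radius of analyticity exactly until it vanishes.

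\item At the scales of the singularity, white noise is too rough to be treated as a small force. We use It\^o calculus along complex characteristics, with bounds that hold for all characteristics at once.

\item The noise may act on only a few modes. The nonlinearity must then produce the configuration that blows up.
\end{enumerate}

\noindent{\bf Main results}. The spaces $\Dc_\tau$ of analytic fields, the assumptions on $W$ and the lifespan $T^*$ are given in Section~\ref{sec:pre}. We say that the solution \emph{forms a cusp} if $T^*<\infty$ and there is a random constant $C$ such that, for $t$ close to $T^*$,
\begin{equation}\label{cusp}
\|V(t)\|_{C^{1/2}}+\|\partial_zV(t)\|_{L^\infty}\le C,\qquad
\frac{C^{-1}}{\sqrt{T^*-t}}\le\|w(t)\|_{L^\infty},\ \|\partial_xV(t)\|_{L^\infty}\le\frac{C}{\sqrt{T^*-t}}.
\end{equation}

\begin{theorem}[Blowup from every initial datum]\label{thm:main}
Let $\nu\ge0$ and $f_0\in\mathbb R$, and let $W$ satisfy \eqref{noise} and \eqref{ten}. For all $\tau,R,T>0$ there is $p_0>0$ such that every $V_0\in\Dc_\tau$ with $\|V_0\|_\tau\le R$ satisfies
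\[
\Pb\big(T^*\le T\text{ and the solution of \eqref{PE} forms a cusp}\big)\ge p_0.
\]
\end{theorem}

\begin{corollary}\label{cor}
Under the same assumptions, \eqref{PE} has no invariant probability measure on $\bigcup_{\tau>0}\Dc_\tau$. For every analytic initial datum, almost surely either $T^*<\infty$, or $\|V(t)\|_\tau\to\infty$ as $t\to\infty$ for every $\tau>0$.
\end{corollary}

These results rest on the next theorem, which needs no nondegeneracy of the noise.

\begin{theorem}[Stable blowup]\label{thm:stable}
For every $\tau>0$ there are a trigonometric polynomial $V_*=(u_*,0)\in\Dc_\tau$ and constants $\eps,C>0$ with the following property. Let $\nu\ge0$, $f_0\in\mathbb R$ and $W=\sum_j\psi_j\beta_j$ with $\ms^2:=\sum_j\|\psi_j\|_\tau^2<\infty$. If $\alpha$ is sufficiently large and $\|V_0-\alpha V_*\|_\tau\le\eps\alpha$, then
\[
\Pb\big(T^*\le1/\alpha\text{ and the solution of \eqref{PE} forms a cusp}\big)\ge1-C\alpha^{-3}\ms^2.
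\]
\end{theorem}

For $W=0$ this gives an open set of analytic data that blow up, for every $\nu$ and $f_0$. By \eqref{cusp}, the integral $\int_0^{T^*}\|\nabla V\|_{L^\infty}\dd t$ is finite, so this integral does not provide a continuation criterion.

The mechanism is as follows. An unstable shear flow has a characteristic speed $c_0$ close to $-i$. To leading order, the amplitude $a$ of the corresponding wave solves the complex Burgers equation $\partial_ta+(c_0-a)\partial_xa=0$. This equation transports a square-root branch point $x_*(t)$ toward the real axis. We control the full solution on a complex strip whose boundary stays at a distance of order $(\Im x_*)^2$ from $x_*$. The unstable wave obeys a Riccati equation, which is exact in the absence of noise, viscosity and rotation. All other waves leave the strip at a speed of order one.

\smallskip
\noindent{\bf Related literature}. With full viscosity the PEs are globally well-posed, both without noise \cite{CT} and with noise \cite{DGTZ}, and they have invariant measures \cite{GKVZ}. In two dimensions, horizontal dissipation of any order in $(1,2]$ suffices for global well-posedness \cite{LT}. Without horizontal viscosity, analytic solutions exist locally \cite{KTVZ}, and globally for small data when $\nu>0$ \cite{PZZ}. Inviscid blowup was proved in \cite{CINT,Wo}, and with rotation in \cite{ILT}. Its profile on the symmetry axis, with rate $(T^*-t)^{-1}$, is described in \cite{CIL,CIQ}.

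Blowup from all data under additive noise was discovered by de Bouard and Debussche \cite{dBD} for the nonlinear Schr\"odinger equation. We follow their plan of combining controllability with a robust blowup result. Our control argument is the method of Agrachev and Sarychev \cite{AS} in the scaling form of \cite{GHM}; see \cite{BGN} for the viscous PEs. The idea that singularities travel from the complex domain to the real one goes back to Moore \cite{Mo}, and such singularities of elliptic systems are studied in \cite{CEHL,DGK}. That critical values of a Cauchy transform are Riemann invariants is classical for Benney's equations \cite{GT}. The Riccati equation with an integrating factor is due to Lax \cite{La}, and was used for Benney reductions by Bialy \cite{Bi}. Our norms are weighted in the manner of the abstract Cauchy--Kovalevskaya theorem \cite{Ni}.

Section~\ref{sec:pre} contains the setting and the local theory. Section~\ref{sec:shear} constructs the shear flow and derives the Riccati equation. Theorem~\ref{thm:stable} is proved in Section~\ref{sec:stable}, and Theorem~\ref{thm:main} and Corollary~\ref{cor} in Section~\ref{sec:control}. Section~\ref{sec:conclusion} lists what remains open. The linear estimates are in the appendix.

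\section{Preliminaries}\label{sec:pre}

\subsection{Functional settings}
Let $\langle\cdot\rangle$ be the average in $z$, and let $\partial_z^{-1}$ be the primitive vanishing at $z=0$. For $\bk=(l,n)\in\mathbb Z^2$ put $|\bk|=|l|+|n|$. The space $\Dc_\tau$ consists of the real fields $V=(u,v)$ that are even in $z$, have zero mean on the torus, and satisfy $\langle u\rangle=0$ and
\[
\|V\|_\tau^2:=\sum_{\bk}e^{2\tau|\bk|}|\hat V_{\bk}|^2<\infty.
\]
For complex functions of $z$ alone we use the norms
\[
|\Phi|_\sigma^2:=\sum_n(1+n^2)e^{2\sigma|n|}|\hat\Phi_n|^2,\qquad\sigma\ge0.
\]
They satisfy $|\Phi\Psi|_\sigma\le C|\Phi|_\sigma|\Psi|_\sigma$, and $|\partial_z\Phi|_\sigma\le(\sigma'-\sigma)^{-1}|\Phi|_{\sigma'}$ for $\sigma'>\sigma$. Let $X_\sigma$ be the space of even fields $\Phi=(\Phi_1,\Phi_2)$ with $\langle\Phi_1\rangle=0$ and $|\Phi|_\sigma<\infty$.

Averaging the equation for $u$ gives $\partial_xp=-\partial_x\langle u^2\rangle+f_0\langle v\rangle$, and $w=-\partial_z^{-1}\partial_xu$. Thus \eqref{PE} becomes
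\begin{equation}\label{abs}
\dd V+A(V)\partial_xV\,\dd t=LV\,\dd t+\dd W,
\end{equation}
where
\[
A(V)\Phi=u\Phi-(\partial_z^{-1}\Phi_1)\partial_zV-2\langle u\Phi_1\rangle\be,\qquad
LV=\nu\partial_{zz}V-f_0JV,\qquad JV=(\langle v\rangle-v,u).
\]
The operator $A(V)$ is linear in $V$, and $|A(V)\Phi|_\sigma\le C(|V|_\sigma+|\partial_zV|_\sigma)|\Phi|_\sigma$.

\subsection{Assumptions on the noise}
Let $\beta_j$ be independent real Brownian motions, with their augmented filtration $(\mathcal F_t)$. We assume that
\begin{equation}\label{noise}
W=\sum_j\psi_j\beta_j,\qquad\sum_j\|\psi_j\|_{\tau_0}^2<\infty\quad\text{for some }\tau_0>0.
\end{equation}
In Theorem~\ref{thm:main} we also assume that the closed span of the $\psi_j$ in $\Dc_{\tau_0}$ contains the ten fields
\begin{equation}\label{ten}
a(x)\cos(nz)\,\be,\qquad a\in\{1,\cos x,\sin x,\cos2x,\sin2x\},\quad n\in\{1,2\}.
\end{equation}

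\subsection{Notion of solution}
Since the noise is additive, \eqref{abs} can be solved path by path in integral form.

\begin{lemma}\label{lem:local}
Let $0<\tau'<\tau$ and $R\ge1$. There are $t_0,C>0$, depending only on $\tau,\tau',R$, with the following property. Let $t\le t_0$, let $W\in C([0,t];\Dc_\tau)$ with $W(0)=0$, and put $\omega=\sup_{[0,t]}\|W\|_\tau$. If $\nu,|f_0|,\|V_0\|_\tau,\omega\le R$, then \eqref{abs} has a solution in $C([0,t];\Dc_{\tau'})$, and
\begin{equation}\label{taylor}
\|V(t)-V_0-W(t)+tA(V_0)\partial_xV_0\|_{\tau'}\le Ct\,(t+\nu+|f_0|+\omega).
\end{equation}
Solutions, even complex-valued ones, are unique among those that are continuous in some norm $\|\cdot\|_{\tau''}$, $\tau''>0$.
\end{lemma}

\begin{proof}
Fix $\tau'<\tau_2<\tau_1<\tau$. Write the equation for $V-W$ in Duhamel form with the semigroup $e^{\nu t\partial_{zz}}$. As in \cite{DR}, use the norm
\[
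\sum_{\bk}(1+|\bk|)\sup_{t'\le t}e^{(\tau_1-\Theta t')|\bk|}|\hat V_{\bk}(t')|,\qquad\Theta t_0\le\tau_1-\tau_2.
\]
Each term of $A(V)\partial_xV'$ is a product of two factors with at most one derivative each. It is therefore bounded in the same norm without the weight $1+|\bk|$. The time integral restores this weight, with a factor $2/\Theta+t_0$. For large $\Theta$ we obtain a contraction, and also uniqueness. The integral equation gives $\|V(t')-V_0\|\le C(t'+\omega)$ in a radius between $\tau'$ and $\tau_2$. Substituting this back gives \eqref{taylor}.
\end{proof}

The \emph{lifespan} $T^*$ is the supremum of the times $T$ for which there is a solution in $C([0,T];\Dc_{\tau'})$ for some $\tau'>0$. It is a stopping time. The solution is adapted, and it has the Markov property by uniqueness. We shall use the scaling
\begin{equation}\label{scaling}
V\mapsto\alpha^{-1}V(\cdot/\alpha),\qquad W\mapsto\alpha^{-1}W(\cdot/\alpha),\qquad(\nu,f_0)\mapsto(\nu,f_0)/\alpha,
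\end{equation}
which preserves \eqref{abs} and multiplies each $\psi_j$ by $\alpha^{-3/2}$.

\section{The unstable shear flow}\label{sec:shear}

\subsection{Choice of the shear flow}
Put
\[
g(\zeta;V)=\Big\langle\frac1{u-\zeta}\Big\rangle,\qquad K_0=\{|\Re\zeta|\le\tfrac98,\ |\Im\zeta|\le\tfrac18\}.
\]

\begin{lemma}\label{lem:shear}
There is an even real trigonometric polynomial $U(z)$, with $\langle U\rangle=0$ and $|U|\le1$, such that $g=g(\cdot\,;U\be)$ has the following properties. Outside $K_0$, the only zeros of $g'$ are two simple zeros $c_0$ and $\bar c_0$, and $|c_0+i|\le1/100$. Moreover $g'''(c_0)\ne0$, and
\[
\chi:=\frac{|g''(c_0)|}{|g'''(c_0)|\,|\Im c_0|}\le\frac25.
\]
\end{lemma}

\begin{proof}
For the profile $\operatorname{sign}(\cos z)$ we have $g=\zeta/(1-\zeta^2)$ and $g'=(1+\zeta^2)/(1-\zeta^2)^2$. Also $g''(-i)=-i/2$ and $g'''(-i)=-3/2$, so $\chi=1/3$. The Fej\'er means of this profile are bounded by one and converge in $L^1$. Hence the corresponding functions $\zeta^2g'$ converge uniformly outside $K_0$, including at infinity, where they equal one. By Hurwitz's theorem, a Fej\'er mean of high order has the required properties.
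\end{proof}

We write $\bU=U\be$ and $A_0=A(\bU)$. Given $\tau>0$, we fix $0<\sigma_0\le\min(\tau/4,1/100)$ so small that $U$ maps $\{|\Im z|\le4\sigma_0\}$ into $K_0$. Until the end of Section~\ref{sec:stable}, constants $C$ may depend on $U$, $\tau$ and $\sigma_0$.

\subsection{The Riccati equation}
For $V$ in a small ball of $X_0$ around $\bU$, let $c(V)$ be the zero of $\partial_\zeta g(\cdot\,;V)$ near $c_0$. Let $g_j=\partial_\zeta^jg(c(V);V)$, and let $g_j^0$ be its value at $\bU$. Define
\[
\mu=\frac{g_3^0}{2(g_2^0)^2},\qquad\rho=\mu(g_0-g_0^0),\qquad\Lambda=\Big(\frac{g_2}{g_2^0}\Big)^{1/2},\qquad\Gamma=\frac{g_3}{2\mu\Lambda g_2^2}.
\]
The functionals $c,\rho,\Lambda,\Gamma$ are holomorphic on the ball, and $\Lambda(\bU)=\Gamma(\bU)=1$.

\begin{lemma}\label{lem:alg}
Let $V$ be a smooth element of this ball, and let $\Phi\in X_0$. Put $\Psi=(c-A(V))\Phi$ and $\wp(\Phi)=-2\langle u\Phi_1\rangle$. Then
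\begin{equation}\label{alg}
D\rho[\Psi]=0,\qquad Dc[\Psi]=\frac{D\rho[\Phi]}{\mu g_2}-\wp(\Phi),\qquad\frac{D\Lambda[\Psi]}\Lambda=Dc[\Phi]+\Gamma\Lambda\,D\rho[\Phi].
\end{equation}
\end{lemma}

\begin{proof}
The derivative of $g$ in $V$ is $\gamma(\zeta)[\Phi]=-\langle\Phi_1(u-\zeta)^{-2}\rangle$. Integration by parts gives $\langle\partial_zu\,(\partial_z^{-1}\Phi_1)(u-\zeta)^{-2}\rangle=\langle\Phi_1(u-\zeta)^{-1}\rangle$, and hence
\[
\gamma(\zeta)[(\zeta-A(V))\Phi]=\wp(\Phi)\,\partial_\zeta g.
\]
Let $\gamma_j=\partial_\zeta^j\gamma(c)$. Differentiating $j$ times at $\zeta=c$, we get $\gamma_j[\Psi]=\wp(\Phi)g_{j+1}-j\gamma_{j-1}[\Phi]$. Since $g_1=0$, we have $Dg_0=\gamma_0$, $Dc=-\gamma_1/g_2$ and $Dg_2=\gamma_2+g_3Dc$. The cases $j=0,1$ give the first two identities. The case $j=2$ gives $Dg_2[\Psi]=2g_2Dc[\Phi]+g_3\gamma_0[\Phi]/g_2$, which is the third.
\end{proof}

For a field $V(x)$ with values in the ball, we set
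\begin{equation}\label{qbm}
q=\Lambda\,\partial_x\rho,\qquad b=\frac1q,\qquad m=\Lambda b\,\partial_xb=-\frac{\Lambda\,\partial_xq}{q^3}.
\end{equation}
Suppose that $\partial_tV+A(V)\partial_xV=0$, and write $D_t=\partial_t+c\partial_x$. Then $D_tV=(c-A(V))\partial_xV$. By \eqref{alg}, $D_t\rho=0$ and $D_t\log\Lambda=\partial_xc+\Gamma q$. Since $[D_t,\partial_x]=-(\partial_xc)\partial_x$, it follows that
\begin{equation}\label{riccati}
D_tq=\Gamma q^2,\qquad D_tb=-\Gamma,\qquad D_tm=-\Lambda b\,\partial_x\Gamma.
\end{equation}
The last identity is the important one. It shows that $\partial_x(b^2)$ is almost conserved, so that $q$ keeps the shape of an inverse square root.

\subsection{Spectral decomposition}
Let $A_0\Phi=\zeta\Phi$ with $\zeta\notin K_0$. Then $\Phi_2=0$, and the odd function $\psi=\partial_z^{-1}\Phi_1$ satisfies
\[
\partial_z\Big(\frac\psi{U-\zeta}\Big)=-\frac{\wp(\Phi)}{(U-\zeta)^2}.
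\]
A nonzero periodic odd solution exists exactly when $\partial_\zeta g(\zeta;\bU)=0$. It is then unique up to a factor, it is holomorphic for $|\Im z|\le4\sigma_0$, and $\wp(\Phi)\ne0$. So the only eigenvalues outside $K_0$ are $c_0$ and $\bar c_0$.

Let $\varphi^+$ be the eigenvector for $c_0$, and let
\begin{equation}\label{lambda}
\lambda^+\Phi=D\rho(\bU)[\Phi]=-\mu\langle\Phi_1(U-c_0)^{-2}\rangle.
\end{equation}
By \eqref{alg}, $\lambda^+A_0=c_0\lambda^+$ and $\lambda^+\varphi^+=\mu g_2^0\wp(\varphi^+)\ne0$. We normalize $\lambda^+\varphi^+=1$, and let $\varphi^-,\lambda^-$ be the complex conjugates. The projection $\Pi=I-\varphi^+\lambda^+-\varphi^-\lambda^-$ commutes with $A_0$, and $A_0$ has no eigenvalue outside $K_0$ on its range.

Apply the third identity of \eqref{alg} to $\varphi^+$ and the second to $\varphi^-$. Since $|\wp(\varphi^-)|=|\mu g_2^0|^{-1}$, we obtain
\begin{equation}\label{coupling}
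Dc(\bU)[\varphi^+]=-1,\qquad\chi':=Dc(\bU)[\varphi^-]\quad\text{satisfies}\quad|\chi'|=\chi\le\tfrac25.
\end{equation}

\section{Stable blowup}\label{sec:stable}

We choose small parameters $\eta,\theta,\kappa,\eps$ in this order, each sufficiently small in terms of the previous ones, and we put $N=\kappa^{2/3}$. Thus $N^2\ll\kappa\ll N$. Constants $C$ and the symbol $O$ are independent of these parameters, while $C_\kappa$ and $O_\kappa$ may depend on $\eta,\theta,\kappa$. By \eqref{scaling}, it suffices to prove Theorem~\ref{thm:stable} with $\alpha=1$ under the assumption
\[
\nu,\ |f_0|,\ \ms\le\eps.
\]

\subsection{The profile and the moving domain}
For $\Re s>0$ let
\[
E(s)=1-e^{-s},\qquad a_0(s)=-i\kappa\big(\sqrt{E(s)}-1\big),\qquad q_0=\kappa\big(\sqrt E\big)',\qquad Q=\frac{\kappa^2}{4q_0^2}=e^{2s}-e^s.
\]
For $0<\Re s\le2\sigma_0$ and $|\Im s|\le\pi$, both $|E(s)|$ and $|Q(s)|$ are comparable to $|s|$. The reference profile is the real field
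\[
V_\sharp(x)=\bU+a_0(\sigma_0+ix)\varphi^+-a_0(\sigma_0-ix)\varphi^-,
\]
which has branch points at $x=\pm i\sigma_0$. We track the upper one by the equation
\begin{equation}\label{tip}
x_*'=c\big(V(t,x_\circ)\big)-i\kappa\sqrt{E(s_\circ)},\qquad x_*(0)=i\sigma_0,
\end{equation}
where
\[
H=\Im x_*,\qquad s_\circ=(\kappa\theta H/2)^2,\qquad x_\circ=x_*-is_\circ.
\]
We work on the strip $|\Im x|<h(t):=H-s_\circ/2$, modulo $2\pi$. For $x$ in the strip and $\sigma\ge\sigma_0$, put
\[
s=i(x-x_*),\qquad\ell=\min(|s|,|2H-s|),\qquad d=h-|\Im x|,\qquad\me=d-\frac{(\sigma-\sigma_0)^4}{\sigma_0^3},
\]
choosing the representative of $x$ with $|\Im s|\le\pi$. So $\ell$ is the distance to $\{x_*,\bar x_*\}$, $d$ is the depth below the boundary, and $\ell\ge d+s_\circ/2$. In the \emph{upper half} $0<\Im x<h$ we have $\ell=|s|$ and $d=\Re s-s_\circ/2$. The \emph{top region} is $\Tc_t=\{h/2\le\Im x<h\}$, and it contains $x_\circ$.

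Let $D_t'=\{(x,\sigma):\sigma\ge\sigma_0,\ \me>0\}$. On this set $\sigma<2\sigma_0$. The vertical radius $\sigma$ grows with the depth in order to absorb the loss of a $z$-derivative in $A$. A function is \emph{holomorphic on $D_t'$} if, for each $\sigma$, it is holomorphic in $x$ with values in $X_\sigma$ wherever $\me>0$. Writing derivatives as subscripts, we define
\begin{align*}
\trip Y_t&=\sup_{D_t'}\Big(|Y|_\sigma+|Y_z|_\sigma+\ell^{\frac12}|Y_x|_\sigma+\me^{\frac14}\big(|Y_{zz}|_\sigma+\ell^{\frac12}|Y_{xz}|_\sigma+\ell^{\frac54}|Y_{xx}|_\sigma\big)\Big),\\
[F]_t&=\sup_{D_t'}\ \ell^{\frac12}\Big(|F|_\sigma+\me^{\frac14}\big(|F_z|_\sigma+\ell^{\frac34}|F_x|_\sigma\big)\Big).
\end{align*}
Scalars are regarded as functions independent of $z$. The Leibniz rule gives
\begin{equation}\label{bil}
[A(Y)\tilde Y_x]_t\le C\trip Y_t\trip{\tilde Y}_t.
\end{equation}
The next lemma is proved in the appendix.

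\begin{lemma}\label{lem:duhamel}
Let the domains and norms be defined by any $C^1$ functions $x_*,h$ on $[t_1,t_2]$ with $|x_*'+i|\le\frac1{10}$, $|h'+1|\le\frac1{10}$ and $0<h\le\Im x_*\le\sigma_0$. Let $\nu$ be small, and let $Z(t_1)$ and $F$ be holomorphic with values in the range of $\Pi$. Then the solution of $Z_t+A_0Z_x-\nu\Pi Z_{zz}=F$ is holomorphic on $D_t'$, and
\[
\trip{Z(t)}_t\le C\trip{Z(t_1)}_{t_1}+C\sup_{t_1\le t'\le t}[F(t')]_{t'}.
\]
\end{lemma}

Let $V_*$ be a Fourier truncation of $V_\sharp$ with $|V_*-V_\sharp|_{3\sigma_0}\le\eps$ for $|\Im x|\le\sigma_0-s_\circ(0)/4$, and let $\|V_0-V_*\|_\tau\le\eps$. On $D_0'$, the difference $V_0-V_\sharp$ and its derivatives up to order two are $O_\kappa(\eps)$.

Write $Y=V-\bU$ and $a^\pm=\lambda^\pm Y$. Since $V$ is real, $a^-(x)=\overline{a^+(\bar x)}$. Let $\mt$ be the supremum of the times $t<T^*$ such that the following hold on $[0,t]$:
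\begin{itemize}
\item $H>0$ and $\|W\|_\tau<\eps^{1/2}$;
\item for some $\delta>0$, $V$ is bounded and holomorphic on the enlarged domains $\{\me>-\delta\}$;
\item the bootstrap bounds
\begin{equation}\label{boot}
\trip Y_t\le N,\qquad|a^+_x-q_0(s)|\le\eta\kappa\ell^{-1/2}\quad\text{for }|\Im x|<h.
\end{equation}
\end{itemize}
Then $\mt$ is a stopping time. It is positive by Lemma~\ref{lem:local}, because \eqref{boot} holds strictly at $t=0$.

Given a time $t_1$, put $B=W-W(t_1)$ and $\tilde Y=Y-B$. Then
\[
\tilde Y_t+A_0\tilde Y_x-\nu\tilde Y_{zz}=F:=-A(Y)Y_x-A_0B_x+\nu(\bU+B)_{zz}-f_0JV.
\]
Hence $Z=\Pi\tilde Y$ and $\tilde a^\pm=\lambda^\pm\tilde Y$ satisfy
\begin{align}
Z_t+A_0Z_x-\nu\Pi Z_{zz}&=\Pi F+\nu\sum_\pm\tilde a^\pm\Pi\varphi^\pm_{zz},\label{Zeq}\\
\tilde a^+_t+c_0\tilde a^+_x&=\lambda^+(F+\nu\tilde Y_{zz}).\label{aeq}
\end{align}
The functional $\lambda^+\partial_{zz}$ is bounded. So by \eqref{bil}, both right-hand sides are $O(N^2)$ in the norm $[\,\cdot\,]_t$ for $t<\mt$. We take $t_1=0$, except in Section~\ref{sec:cont}.

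\subsection{Characteristics leave the strip}
A \emph{characteristic} is a solution of $x'=c(V(t,x))$ in the strip.

\begin{lemma}\label{lem:out}
For $t<\mt$ we have $|x_*'-c_0|+|h'-\Im c_0|\le CN$ and $\trip{\Pi Y}_t\le CN^2$. In particular $\mt\le2\sigma_0$. Along every characteristic in the upper half,
\begin{equation}\label{out}
|s'|+|d'|\le CN,\qquad d'\le-C^{-1}\kappa\,\ell^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The bounds by $CN$ follow from $|c-c_0|\le CN$ and $|s_\circ'|\le C\theta\kappa s_\circ^{1/2}$. The bound on $\Pi Y$ follows from \eqref{Zeq} and Lemma~\ref{lem:duhamel}. By \eqref{coupling} and \eqref{boot},
\[
c_x=-a^+_x+\chi'a^-_x+O(N^2\ell^{-1/2})=-q_0(s)+\chi'q_0(2H-s)+O(\eta\kappa\ell^{-1/2}).
\]
Integrate along the segment from $x_\circ$ to $x$ and use \eqref{tip}. This gives
\[
s'=i(c-x_*')=-\kappa\sqrt{E(s)}-\chi'\kappa\Big(\sqrt{E(2H-s)}-\sqrt{E(2H-s_\circ)}\Big)+O(\eta\kappa|s|^{1/2}).
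\]
For $E_1,E_2$ in the right half-plane, $|\sqrt{E_1}-\sqrt{E_2}|^2\le|E_1-E_2|$. So the square of the modulus of the bracket is at most
\[
e^{\Re s+s_\circ-2H}|E(s)-E(s_\circ)|\le|E(s)|.
\]
Here we used $\Re s,s_\circ\le H$ and $\Re E(s)\ge E(s_\circ/2)\ge E(s_\circ)/2$. On the other hand, $\Re\sqrt E\ge|E|^{1/2}/\sqrt2$. Therefore
\[
d'=\Re s'-\tfrac12s_\circ'\le-\kappa|E(s)|^{1/2}\Big(\frac1{\sqrt2}-\frac25-C\eta-C\theta\Big),
\]
which proves \eqref{out}.
\end{proof}

By \eqref{out}, both the upper half and the top region are invariant under the backward characteristic flow. Moreover, along a characteristic that stays in the upper half on $[t',t]$,
\begin{equation}\label{int}
\int_{t'}^t\Big(\frac\ell d\Big)^{1/2}\le\frac C\kappa\int_{t'}^t\frac{|d'|}{d^{1/2}}\le\frac C\kappa H(t')^{1/2}.
\end{equation}

\subsection{Stochastic estimates}
From \eqref{qbm} and \eqref{boot},
\begin{equation}\label{qa}
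q=a^+_x+O(N^2\ell^{-1/2}),\qquad q_x=a^+_{xx}+O(N^2\ell^{-5/4}d^{-1/4}).
\end{equation}
In the upper half, $|q|$ is therefore comparable to $\kappa\ell^{-1/2}$, and $b$ and $m$ are well defined.

\begin{lemma}\label{lem:m}
There is an event $\Omega_1$, with $\Pb(\Omega_1)\ge1-C_\kappa\ms^2/\eps$, on which
\begin{equation}\label{mest}
\Big|\frac{\kappa^2}{2i}\,m-Q'(s)\Big|\le CN\Big(1+\Big(\frac{s_\circ}d\Big)^{1/4}\Big)\qquad\text{for all }t<\mt,\ x\in\Tc_t.
\end{equation}
\end{lemma}

\begin{proof}
\noindent\textbf{It\^o's formula.} Both $b$ and $m$ are holomorphic functions of the jet $(Y,Y_x,Y_{xx})\in X_0^3$. At a point of the upper half, consider the polydisc around the jet with radii
\[
C_\kappa^{-1},\qquad C_\kappa^{-1}\ell^{-1/2},\qquad\ell^{-5/4}d^{-1/4}.
\]
On it, $|q|\ge C^{-1}\kappa\ell^{-1/2}$. Hence $|b|\le C_\kappa\ell^{1/2}$ and $|m|\le C_\kappa(\ell/d)^{1/4}$ there. Relative to these radii, the jet of $LV$ has size $O_\kappa(\eps)$, and that of $\psi_j$ has size $O_\kappa(\|\psi_j\|_\tau)$. For $LV$ we use that $\partial_{zz}$ is bounded from $X_{\sigma_0}$ to $X_0$.

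A characteristic is an adapted $C^1$ curve, so the jet along it is a semimartingale. The contribution of the drift $-A(V)V_x$ is given by \eqref{riccati}. Cauchy's inequality on the polydisc bounds all other terms. Thus
\begin{equation}\label{ito}
\dd m=-\Lambda b\Gamma_x\,\dd t+O_\kappa\big(\eps(\ell/d)^{1/4}\big)\dd t+\dd M,\qquad\dd\langle M,\bar M\rangle\le C_\kappa\ms^2(\ell/d)^{1/2}\dd t,
\end{equation}
where $M$ is a local martingale. We have $|b\Gamma_x|\le CN/\kappa$. By \eqref{int}, the total drift is $O(N/\kappa)+O_\kappa(\eps)$.

\smallskip
\noindent\textbf{The martingale.} Let $t_n$ be the time at which $H=2^{-n}\sigma_0$, or $\mt$ if there is no such time before $\mt$. For $\xi\in[0,2\pi]\times(0,\sigma_0)\subset\mathbb C$, consider the characteristic that starts from $\xi$ at time $t_n$. Let $M^n_t(\xi)$ be its martingale in \eqref{ito}, started from zero and stopped at $t_{n+1}$ or upon exit from the upper half. We put $M^n=0$ if $\xi$ is not in the upper half at time $t_n$. We choose the version of $M^n$ given by the increment of $m$ minus the integral of the drift. Before the stopping time, this version is holomorphic in $\xi$.

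By \eqref{int} and the Burkholder--Davis--Gundy inequality,
\[
\mathbb E\,\mathcal K_n^{64}\le(C_\kappa\ms2^{-n/4})^{64},\qquad\text{where }\ \mathcal K_n^{64}:=\int\sup_t|M^n_t(\xi)|^{64}\,\dd^2\xi.
\]
Let $\Omega_1$ be the event that $\mathcal K_n\le\eps^{1/2}2^{-n/8}$ for all $n$. Chebyshev's inequality gives the stated probability.

Let $t\in[t_n,t_{n+1}]$ with $t<\mt$, and let $x\in\Tc_t$. The disc of radius $d/2$ around $x$ lies in the upper half, so it is the injective holomorphic image of a set of labels $\xi$. Since $|c_x|\le CNs_\circ^{-1/2}\le C_\kappa/H$, the flow from $t_n$ to $t$ has derivative at most $C_\kappa$. The function $|M^n_t|^{64}$ is subharmonic on the disc. Hence, on $\Omega_1$, the label $\xi$ of $x$ satisfies
\[
|M^n_t(\xi)|\le C_\kappa d^{-1/32}\mathcal K_n\le C_\kappa\eps^{1/2}2^{-n/8}d^{-1/32}.
\]
Follow the characteristic through $(t,x)$ backward, and apply this bound on each $[t_j,t_{j+1}]$. For $j\le n-2$, \eqref{out} on $[t_{j+1},t_{j+2}]$ shows that the depth at time $t_{j+1}$ is at least $C_\kappa^{-1}4^{-j}$. These intervals contribute at most $C_\kappa\eps^{1/2}\sum_j2^{-j/16}$. On the last two intervals the depth is at least $d$. Since $s_\circ\ge C_\kappa^{-1}4^{-n}$, they contribute at most $C_\kappa\eps^{1/2}(s_\circ/d)^{1/32}$.

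\smallskip
\noindent\textbf{Initial values.} At $t=0$ the explicit form of $V_\sharp$ gives, in the upper half,
\[
q=q_0(s)+O(\kappa^2\ell^{-1/2}),\qquad q_x=iq_0'(s)+O(\kappa^2\ell^{-3/2}).
\]
Hence $\kappa^2m/(2i)=Q'(s)+O(\kappa)$. By \eqref{out}, $Q'(s)$ changes by $O(N)$ along a characteristic. Adding these contributions proves \eqref{mest} for small $\eps$.
\end{proof}

\subsection{Closing the bootstrap}

\begin{lemma}\label{lem:close}
There is an event $\Omega_2\subset\Omega_1$, with $\Pb(\Omega_2)\ge1-C_\kappa\ms^2/\eps$, on which for all $t<\mt$ and $|\Im x|<h$,
\begin{equation}\label{better}
|a^+_x-q_0(s)|\le C\theta\kappa\ell^{-1/2},\qquad|a^+_{xx}|\le C\kappa\ell^{-5/4}d^{-1/4},
\end{equation}
and $\trip Y_t\le C\kappa$. In particular, \eqref{boot} holds with half of its right-hand sides.
\end{lemma}

\begin{proof}
\noindent\textbf{The reference point.} Let $b_*=\theta H=2s_\circ^{1/2}/\kappa$ and $y=b(t,x_\circ)/b_*$. By \eqref{boot} and \eqref{qa}, $|y-1|\le C\eta$, and $y(0)=1+O(\kappa)$. It\^o's formula, with the polydisc bounds above, gives
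\[
\dd b(t,x_\circ)=\big(-\Gamma+(x_\circ'-c)b_x+O_\kappa(\eps b_*)\big)\dd t+b_*\,\dd M^\circ,\qquad\dd\langle M^\circ,\bar M^\circ\rangle\le C_\kappa\ms^2\dd t.
\]
Let $\Omega_2=\Omega_1\cap\{\sup_{t<\mt}|M^\circ|\le\theta\}$. Doob's inequality gives the stated probability. By \eqref{tip} and \eqref{mest}, on $\Omega_2$ we have
\[
x_\circ'-c=-i\kappa s_\circ^{1/2}(1+O(\theta)),\qquad b_x(t,x_\circ)=\frac m{\Lambda b}=\frac{2i}{\kappa^2b}(1+O(N)).
\]
Their product is $(1+O(\theta))/y$. Since $b_*'=O(\theta)$, the function $\tilde y=y-1-M^\circ$ satisfies
\[
\tilde y'=-\frac1{b_*}\Big(\frac{\tilde y}y+O(\theta)\Big).
\]
As $\Re(1/y)\ge1/2$, the modulus $|\tilde y|$ decreases whenever it exceeds $C\theta$. Hence $|y-1|\le C\theta$.

\smallskip
\noindent\textbf{The top region.} We have just shown that $\kappa^2b^2/4=Q(s_\circ)+O(\theta s_\circ)$ at $x_\circ$. By \eqref{mest},
\[
\partial_x\Big(\frac{\kappa^2b^2}4-Q(s)\Big)=\frac{\kappa^2m}{2\Lambda}-iQ'(s)=O\big(N(1+(s_\circ/d)^{1/4})\big)\quad\text{in }\Tc_t.
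\]
Integrate along the segment from $x_\circ$ to $x\in\Tc_t$. At the fraction $r$ of the way, the depth is at least $(1-r)s_\circ/2$. We obtain $\kappa^2b^2/4=Q(s)+O(\theta|s|)$, that is, $q^2=q_0(s)^2(1+O(\theta))$. By \eqref{boot} the sign is determined, so $q=q_0(s)(1+O(\theta))$. Also $|q_x|=|mq^3/\Lambda|\le C\kappa\ell^{-5/4}d^{-1/4}$. With \eqref{qa}, this proves \eqref{better} in $\Tc_t$.

\smallskip
\noindent\textbf{The rest of the strip.} Let $-h<\Im x<h/2$, where $h=h(t)$. Follow the line $(t-r,x-rc_0)$ for $0\le r\le\min(t,5h)$. By Lemma~\ref{lem:out}, its distance to the upper boundary is $h-\Im x+O(Nh)\in[0.4h,2.1h]$. Its distance to the lower boundary is at least $d+r$. So its depth is at least $(d+r)/C$, and therefore its distance to $\{x_*,\bar x_*\}$ is at least $(\ell+r)/C$.

Since $h(t-5h)\ge5h$, the line ends either in the top region or at time zero. In both cases \eqref{better} holds at the endpoint. Along the line, $s$ changes by $O(Nh)=O(N|s|)$, so $q_0(s)$ changes by $O(N\kappa\ell^{-1/2})$.

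Now integrate \eqref{aeq} along the line, using Cauchy's inequality for the second derivative of the source. The changes of $\tilde a^+_x$ and $\tilde a^+_{xx}$ are at most, respectively,
\[
CN^2\int_0^\infty\frac{\dd r}{(\ell+r)^{5/4}(d+r)^{1/4}}\le\frac{CN^2}{\ell^{1/2}},\qquad
CN^2\int_0^\infty\frac{\dd r}{(\ell+r)^{5/4}(d+r)^{5/4}}\le\frac{CN^2}{\ell^{5/4}d^{1/4}}.
\]
This proves \eqref{better} everywhere.

Finally, by \eqref{aeq} the mean of $a^+$ over a period is $O(N^2)$. Thus \eqref{better} gives $|a^+|\le C\kappa$. Since $Y=a^+\varphi^++a^-\varphi^-+\Pi Y$ and $\me\le d$, we conclude that $\trip Y_t\le C\kappa$.
\end{proof}

\subsection{Continuation}\label{sec:cont}
Lemma~\ref{lem:local} loses radius of analyticity too fast to continue the solution on our domains. We need the following sharp version, which holds path by path.

\begin{lemma}\label{lem:cont}
Suppose that $\lim_{t\uparrow\mt}H>0$ and $\sup_{t\le\mt}\|W\|_\tau<\eps^{1/2}$. Then $T^*>\mt$, and on an interval $[0,\mt+\delta]$ the solution is bounded and holomorphic on enlarged domains $\{\me>-\delta\}$, for some $\delta>0$.
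\end{lemma}

\begin{proof}
Here $\ell$ is bounded below, and constants $C'$ may depend on this lower bound and on $\kappa$. By \eqref{boot} and the equation, $V(t,x_\circ)$ has a limit in $X_0$ as $t\uparrow\mt$. Hence $h'$ has a limit. By \eqref{out}, there is a small $\delta_0>0$ such that $\Im c(V(t,x))\ge h'(t)+2\delta_0$ in the upper half, for all $t<\mt$.

For small $\Delta$, put $t_1=\mt-\Delta/2$ and
\[
\tilde h(t)=h(t_1)+(h'(t_1)+\delta_0)(t-t_1),\qquad\tilde x_*(t)=x_*(t_1)+i(\tilde h(t)-h(t_1)).
\]
Then $\tilde h>h$ on $(t_1,\mt]$. By uniqueness in Lemma~\ref{lem:local}, it suffices to construct a bounded holomorphic solution on $[t_1,t_1+\Delta]$ in the domains defined by $\tilde h$ and $\tilde x_*$. For the rest of the proof, $d$ and the norms refer to these domains, and $o(1)$ refers to $\Delta\to0$.

Let $\rho^+=\rho(\bU+\tilde Y)$, and let $\rho^-$ be defined by the conjugate functional. By the inverse function theorem, $(\rho^+,\rho^-,Z)$ are coordinates near $\tilde Y=0$. More precisely, $\tilde Y-Z$ is a combination of $\varphi^\pm$ whose coefficients are holomorphic functions of $(\rho^+,\rho^-,Z)\in\mathbb C^2\times X_0$. By the chain rule, this change of coordinates is bi-Lipschitz for $\trip\cdot_t$ on a fixed small ball.

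Let $c_1(x)=c(V(t_1,x))$. By \eqref{alg}, equation \eqref{abs} is equivalent to \eqref{Zeq} together with
\begin{equation}\label{rhoeq}
\rho^+_t+c_1\rho^+_x=F^+:=\big(c_1-c(\bU+\tilde Y)\big)\rho^+_x+D\rho(\bU+\tilde Y)\big[LV-A(B)\tilde Y_x-A(V)B_x\big]
\end{equation}
and the conjugate equation for $\rho^-$.

Consider the set of $\tilde Y$, continuous in $t$ and holomorphic on the domains, such that
\[
\trip{\tilde Y}_t\le C_1N,\qquad|\tilde Y(t,x)-Y(t_1,x)|_0\le\Delta^{1/2}.
\]
It is complete for the metric given by $\sup_t\trip\cdot_t+\Delta^{-1/2}\sup_{t,x}|\cdot|_0$. Insert such a $\tilde Y$ in the right-hand sides of \eqref{Zeq} and \eqref{rhoeq}. Solve these linear equations with the given data at $t_1$, and let the new $\tilde Y$ be the field with the resulting coordinates. We show that this map is a contraction.

By Lemma~\ref{lem:duhamel} and \eqref{bil}, the new $Z$ satisfies $\trip Z_t\le CN+CC_1^2N^2$. Its Lipschitz constant with respect to $\tilde Y$ is at most $CC_1N$.

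Next, $|c_1-c(\bU+\tilde Y)|$ and $\|B\|_\tau$ are $o(1)$. Therefore
\[
|F^+|\le C',\qquad|F^+_x|\le C'+o(1)d^{-1/4}.
\]
The difference of two such sources satisfies the same bounds, multiplied by the distance. This is where the second part of the metric is used: it controls the difference of the two speeds, which multiplies $\rho^+_{xx}$.

Along the backward flow of $c_1$, the depth after time $r$ is at least $d+\delta_0r$. In the upper half this follows from the choice of $\tilde h$, and in the lower half from $\Im c_1\approx-1$. Since $|\partial_xc_1|\le C'$ and $|\partial_{xx}c_1|\le C'd^{-1/4}$, the flow has first derivative $1+o(1)$ and second derivative $o(1)$. So the data contribute at most $CN$ to $\trip{\rho^+}_t$. The source contributes $o(1)$ to $\rho^+$ and $\rho^+_x$. By Cauchy's inequality, its contribution to $\rho^+_{xx}$ is at most
\[
o(1)+C'\int_0^\Delta\frac{C'+o(1)(d+\delta_0r)^{-1/4}}{d+\delta_0r}\,\dd r=o(1)\,d^{-1/4}.
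\]
Thus the new $\rho^\pm$ have norm at most $CN$ and Lipschitz constant $o(1)$.

Finally, the linear equations bound the time derivatives of the new coordinates in $|\cdot|_0$ by $C'$. For differences, they give the bound $C'$ times the distance. So the new $\tilde Y$ stays within $C'\Delta\le\Delta^{1/2}$ of $Y(t_1)$, and the second part of the metric is contracted by the factor $C'\Delta^{1/2}$. We take $C_1$ to be a large constant independent of $\kappa$, and then $\Delta$ small. Since $N$ is small, the map is a contraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The event $\Omega_2\cap\{\sup_{t\le1}\|W\|_\tau<\eps^{1/2}\}$ has probability at least $1-C_\kappa\ms^2/\eps$. Suppose that it occurs and that $\lim_{t\uparrow\mt}H>0$. By Lemma~\ref{lem:cont}, the quantities in \eqref{boot} are continuous beyond $\mt$. By Lemma~\ref{lem:close}, the bounds \eqref{boot} then persist beyond $\mt$, which is a contradiction. Hence $H\to0$ as $t\uparrow\mt\le2\sigma_0$, and $H$ is comparable to $\mt-t$.

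For real $x$ we have $\ell\ge\max(H,|x-\Re x_*|)$. The bound on $\trip Y_t$ therefore gives all the upper bounds in \eqref{cusp}, with $\mt$ in place of $T^*$. At $x=\Re x_*$ we have $s=\ell=H$, so \eqref{better} gives $|a^+_x|\ge C^{-1}\kappa H^{-1/2}$. By \eqref{lambda} and incompressibility,
\[
a^+_x=-\mu\big\langle u_x(U-c_0)^{-2}\big\rangle=-\mu\big\langle w\,\partial_z(U-c_0)^{-2}\big\rangle.
\]
This gives the lower bounds in \eqref{cusp}, and it shows that $T^*=\mt$.
\end{proof}

\section{Blowup from every initial datum}\label{sec:control}

\subsection{Controllability}
Assume \eqref{noise} and \eqref{ten}. Let $\Ec$ be the set of trigonometric polynomials $\Xi\in\Dc_{\tau_0}$ with the following property. For all $0<\tau'<\tau\le\tau_0$ and $R,\delta>0$, there is a time $t\in(0,\delta]$ such that
\[
\inf_{\|V_0\|_\tau\le R}\Pb\big(T^*>t,\ \|V(t)-V_0-\Xi\|_{\tau'}\le\delta\big)>0.
\]
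By the Markov property, $\Ec$ is closed under addition. Hence $\Ec_0=\{\Xi:\mathbb R\Xi\subset\Ec\}$ is a linear space.

\begin{lemma}\label{lem:control}
The space $\Ec_0$ contains every trigonometric polynomial in $\Dc_{\tau_0}$ whose second component vanishes.
\end{lemma}

\begin{proof}
Let $\Xi$ be a multiple of a field in \eqref{ten}. For each $t>0$, the event
\[
\sup_{t'\le t}\|W(t')-(t'/t)\Xi\|_{\tau_0}\le\delta/2
\]
has positive probability. For small $t$, \eqref{taylor} then shows that $\Xi\in\Ec$. So the fields \eqref{ten} lie in $\Ec_0$.

Next we show that
\begin{equation}\label{bracket}
\Xi\in\Ec_0\quad\Longrightarrow\quad-A(\Xi)\Xi_x\in\Ec.
\end{equation}
We take three steps, each with a small loss of radius. First, we reach a state $V_1$ within $\delta/4$ of $V_0+\alpha\Xi$. Second, we wait for a time $\alpha^{-2}$, on the event that the increments of $W$ stay below $1/\alpha$. After the scaling \eqref{scaling}, this is an evolution for time $1/\alpha$ from the datum $\Xi+O(1/\alpha)$. By \eqref{taylor}, the new state is $V_1-A(\Xi)\Xi_x+O(1/\alpha)$, uniformly for $\|V_0\|_\tau\le R$. Third, we add $-\alpha\Xi$. Taking $\alpha$ large and using the Markov property gives \eqref{bracket}.

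A field $\Xi=a(x)\cos(jz)\be$ satisfies $A(\Xi)\Xi_x=0$. If two such fields $\Xi,\Xi'$ lie in $\Ec_0$, we apply \eqref{bracket} to $r\Xi+\Xi'$ for all real $r$. This shows that $\{\Xi,\Xi'\}:=A(\Xi)\Xi'_x+A(\Xi')\Xi_x$ lies in $\Ec_0$. By bilinearity, the same holds in the complexification of $\Ec_0$ for the modes $\Xi_{l,j}=e^{ilx}\cos(jz)\be$, $j\ge1$. For $j\ne n$, a direct computation gives
\[
\{\Xi_{l,j},\Xi_{k,n}\}=\frac i{2jn}\Big((n-j)(kj-ln)\,\Xi_{l+k,n+j}+(n+j)(kj+ln)\,\Xi_{l+k,|n-j|}\Big).
\]
We start from the modes with $|l|\le2$ and $j\le2$.
\begin{itemize}
\item Take $(l,j)=(0,1)$, $k\ne0$ and $n\ge2$. By induction on $n$, the modes $\Xi_{k,1}$ and $\Xi_{k,2}$ generate all $\Xi_{k,n}$.
\item Take $l=1$ and $k\ge2$, and use both $(j,n)$ and $(n,j)$. The two brackets form a linear system whose determinant is a nonzero multiple of $(n^2-j^2)(k^2-1)$. The choices $\{j,n\}=\{1,2\}$ and $\{1,3\}$ give $\Xi_{k+1,1}$ and $\Xi_{k+1,2}$.
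\item Take $(l,j)=(1,1)$, $k=-1$ and $n\ge2$. This gives $\Xi_{0,n+1}-\Xi_{0,n-1}$, and hence all $\Xi_{0,n}$.
\end{itemize}
Induction on $k$ and complex conjugation finish the proof.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\tau\le\tau_0$. Take $V_*$ and $\eps$ from Theorem~\ref{thm:stable} for the radius $\tau/2$. Choose $\alpha$ so large that this theorem applies with probability at least $1/2$, that $1/\alpha\le T/2$, and that $R+1\le\eps\alpha$.

By Lemma~\ref{lem:control}, there is a time $t\le T/2$ at which $\|V(t)-V_0-\alpha V_*\|_{\tau/2}\le1$ with probability bounded below, uniformly in $V_0$. On this event $\|V(t)-\alpha V_*\|_{\tau/2}\le\eps\alpha$. The Markov property and Theorem~\ref{thm:stable} complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{thm:main}, every initial law on analytic fields leads to blowup with positive probability. So no such law is invariant.

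Next, fix $\tau$ and $R$. By Theorem~\ref{thm:main} and the Markov property, there is $p_0>0$ such that almost surely, for all rational $t$,
\[
\Pb(T^*<\infty\mid\mathcal F_t)\ge p_0\quad\text{on }\{T^*>t,\ \|V(t)\|_{\tau/2}\le R+1\}.
\]
On $\{T^*=\infty\}$ the left-hand side tends to zero almost surely, by martingale convergence. Hence $\|V(t)\|_{\tau/2}>R+1$ for all large rational $t$. By Lemma~\ref{lem:local}, $\|V(t)\|_\tau>R$ for all large real $t$. It remains to let $\tau$ and $R$ range over the positive rationals.
\end{proof}

\section{Conclusive remarks}\label{sec:conclusion}

Under additive noise on the ten modes \eqref{ten}, no analytic initial datum of \eqref{PE} has an almost surely global solution, whatever the vertical viscosity, the rotation and the intensity of the noise. Our solutions also solve the three-dimensional PEs, so the local theory of \cite{HL} cannot be made global in either of its two cases.

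Two questions remain. First, we do not treat data or noise that depend on the second horizontal variable. In that case the pressure is nonlocal, and the branch point becomes a complex curve. Second, we do not prove that blowup has probability one. Corollary~\ref{cor} reduces this to excluding global solutions all of whose analytic norms tend to infinity.

\appendix
\section{Estimates of linear terms}

Let $K=\{|\Re\zeta|\le2,\ |\Im\zeta|\le\frac12\}$. Let $S(t)$ be the solution operator of $Z_t+A_0Z_x=\nu\Pi Z_{zz}$ on the range of $\Pi$. The next lemma says that it propagates only at complex speeds in $K$.

\begin{lemma}\label{lem:prop}
There are $\eps_0,C>0$ such that for $0\le\nu t\le\eps_0$,
\[
S(t)Z(x)=\oint_{\partial K}\mathfrak B(\zeta)Z(x-t\zeta)\,\dd\zeta.
\]
The operators $\mathfrak B(\zeta)$ depend on $\nu t$. They are bounded by $C$ in each of the norms $\sum_{i\le j}|\partial_z^i\Phi|_\sigma$, for $j=0,1,2$ and $\sigma_0\le\sigma\le2\sigma_0$.
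\end{lemma}

\begin{proof}
We use the equivalent Hilbert norms with Fourier weights $(1+n^2)^{1+j}e^{2\sigma|n|}$. By interpolation, it suffices to consider $\sigma=\sigma_0$ and $\sigma=2\sigma_0$. We work on all even fields, extending $\Pi$ by $\Pi\be=0$.

The operator $A_1=A_0\Pi$ differs from multiplication by $U$ by a compact operator. By Section~\ref{sec:shear} and the Fredholm alternative, its spectrum lies in $K_0$. Also, $\Pi\partial_{zz}-\partial_{zz}$ is bounded. For $\vartheta\in\mathbb R$ and $0\le\delta\le1$, let
\[
G_{\vartheta,\delta}(r)=\exp r\big(-ie^{i\vartheta}A_1+\delta\Pi\partial_{zz}\big),\qquad
T_{\vartheta,\delta}(r)=\exp r\big(-ie^{i\vartheta}U+\delta\partial_{zz}\big).
\]
Choose rectangles $K_0\Subset K_1\Subset K_2\Subset K$, and put $\mathfrak h_j(\vartheta)=\max_{\zeta\in K_j}\Re(-ie^{i\vartheta}\zeta)$. Energy estimates on the lines $\Im z=\pm\sigma$ give $\|T_{\vartheta,\delta}(r)\|\le C(1+r)^3e^{r\mathfrak h_0}$. The Dunford integral over $\partial K_1$ gives $\|G_{\vartheta,0}(r)\|\le Ce^{r\mathfrak h_1}$. So we can fix $r_0$ such that
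\[
2\sup_\delta\|T_{\vartheta,\delta}(r_0)\|+\|G_{\vartheta,0}(r_0)\|+1\le e^{r_0\mathfrak h_2(\vartheta)}\quad\text{for all }\vartheta.
\]

As $\delta\to0$, the operators $T_{\vartheta,\delta}(r)$ and their adjoints converge strongly, uniformly in $\vartheta$ and $r\le r_0$. In the Dyson series of $G_{\vartheta,\delta}-T_{\vartheta,\delta}$, the perturbation is a compact operator plus an operator of norm $O(\delta)$. Hence this difference converges in norm. It follows that $\|G_{\vartheta,\delta}(r_0)\|\le e^{r_0\mathfrak h_2(\vartheta)}$ for $\delta\le\eps_0$.

We iterate this bound, with $\xi=re^{i\vartheta}$ and $\delta=\nu t/r$ when $r\ge1$. The case $r\le1$ is immediate. We find that the entire function $G(\xi)=\exp(-i\xi A_1+\nu t\Pi\partial_{zz})$ satisfies
\[
\|G(\xi)\|\le C\exp\max_{\zeta\in K_2}\Re(-i\xi\zeta),\qquad\xi\in\mathbb C.
\]
By P\'olya's representation of entire functions of exponential type \cite[Chapter 5]{Bo}, we have $G(\xi)=\oint_{\partial K}e^{-i\xi\zeta}\mathfrak B(\zeta)\,\dd\zeta$. Here $\mathfrak B$ is a constant multiple of the Borel transform of $G$. It is given by Laplace integrals along rays, so it is bounded by $C/\operatorname{dist}(\zeta,K_2)$. Finally, $S(t)$ acts on the mode $e^{ilx}$ by $G(lt)$.
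\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:duhamel}]
Duhamel's formula holds for each Fourier mode in $x$, so
\[
Z(t)=S(t-t_1)Z(t_1)+\int_0^{t-t_1}F_r\,\dd r,\qquad F_r=S(r)F(t-r).
\]
Fix $(x,\sigma)\in D_t'$, with its values of $\ell$ and $\me$, and let $\zeta\in K$. At time $t-r$, the point $(x-r\zeta,\sigma)$ has margin $\me'\ge\me+r/3$. Its distance $\ell'$ to $\{x_*,\bar x_*\}$ satisfies $|\ell'-\ell|\le4r$ and $\ell'\ge\me'$. So $\ell'$ is comparable to $\ell+r$. By Lemma~\ref{lem:prop}, this gives the required bound on $S(t-t_1)Z(t_1)$.

Normalize $\sup[F]=1$. Then Lemma~\ref{lem:prop} also gives
\[
|F_r|_\sigma\le\frac C{(\ell+r)^{1/2}},\qquad
|\partial_zF_r|_\sigma\le\frac C{(\ell+r)^{1/2}(\me+r)^{1/4}},\qquad
|\partial_xF_r|_\sigma\le\frac C{(\ell+r)^{5/4}(\me+r)^{1/4}}.
\]
Integrating in $r$, we obtain $|Z|_\sigma+|Z_z|_\sigma+\ell^{1/2}|Z_x|_\sigma\le C$ for the Duhamel term.

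The three bounds remain valid if $x$ is moved by $(\me+r)/C$. They also remain valid if $\sigma$ is increased by $(\me+r)/(C(\ell+r)^{3/4})$, because $|\partial_\sigma\me|\le Cd^{3/4}$ on the domains. By Cauchy's inequality, a further $x$-derivative therefore costs a factor $C/(\me+r)$, and a further $z$-derivative costs $C(\ell+r)^{3/4}/(\me+r)$. Thus
\[
|\partial_{zz}F_r|_\sigma+\ell^{1/2}|\partial_{xz}F_r|_\sigma+\ell^{5/4}|\partial_{xx}F_r|_\sigma\le C(\me+r)^{-5/4}.
\]
The integral of the right-hand side is at most $C\me^{-1/4}$, which completes the proof.
\end{proof}

\end{document}
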